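\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\vol}{\operatorname{vol}}

\title{Collapsing Riemannian Submersions\\ with Positive Sectional Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Riemannian submersion from a closed manifold with sectional curvature at least one onto a base of bounded geometry can have small fibers of positive dimension only if they are circles. Thus the Petersen--Wilhelm inequality, now known to fail in general, holds for collapsing submersions. We also prove that the even-dimensional total spaces fall into finitely many homeomorphism types. No upper curvature bound is imposed on the total space.
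\end{abstract}

\section{Introduction}

Riemannian submersions have long been the main source of manifolds with positive sectional curvature. By O'Neill's formula \cite{ON66}, positivity passes from the total space to the base. Much less is known about what it forces on the fibers. The Hopf fibrations are the basic examples, and in each of them the fiber has smaller dimension than the base.

Petersen and Wilhelm conjectured that this inequality holds for every Riemannian submersion between closed positively curved manifolds. Amann and Kennard \cite{AK15} and Gonz\'alez-\'Alvaro and Radeschi \cite{GR18} verified it for the classical examples. The conjecture has recently been disproved. Li and Petersen \cite{LP26} construct positively curved submersions \(S^n\times S^n\to S^n\) for \(n=3,7\), and they credit the case \(n=2\) to Cavenaghi, Georgiev, and Speran\c ca. Liu and Xu \cite{LX26} obtain five-dimensional fibers over \(S^2\).

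These examples leave open the collapsing form of the question: how many dimensions can be lost when the fibers shrink to points while the curvature of the total space stays above one? See \cite{Fu90,Wi92,Ya91} for background on collapse. If the curvature is also bounded above, collapse takes place along local group actions. Rong \cite{Ro96} and Petrunin, Rong, and Tuschmann \cite{PRT99} studied these actions in positive curvature, where the theorems of Berger \cite{Be66} and Sugahara \cite{Su82} on Killing fields become available. With a lower bound alone there is no such symmetry, and the fibers need not resemble tori. For instance, shrinking the fibers of \(S^7\to S^4\) preserves positivity, although the least curvature tends to zero.

Several restrictions are known without an upper bound. Gonz\'alez-\'Alvaro and Guijarro \cite{GG16} bound the fiber dimension in terms of the geometry of the base. Speran\c ca \cite{Sp18} excludes odd-dimensional bases when the holonomy is bounded. Tapp \cite{Ta02} proves finiteness theorems for submersions whose total spaces are assumed not to collapse.

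Let \(\pi:M^{m+k}\to B^m\) be a smooth Riemannian submersion between closed connected manifolds, with \(m\geq2\) and \(k\geq1\). For a constant \(\Lambda\geq1\), assume that
\begin{equation}\label{eq:H}
 \sec_M\geq1,\qquad \sec_B\leq\Lambda,\qquad \inj_B\geq\Lambda^{-1}.
\end{equation}
Every fixed base satisfies the last two conditions for some \(\Lambda\). We prove two theorems.

\begin{theorem}\label{thm:main}
There is \(\eps=\eps(m,\Lambda)>0\) with the following property. If \eqref{eq:H} holds and some fiber has diameter less than \(\eps\) in \(M\), then the fibers are circles and \(m\) is even. In particular, \(k<m\).
\end{theorem}

\begin{theorem}\label{thm:even}
If \eqref{eq:H} holds and \(\dim M\) is even, then \(\vol M\geq v(m,\Lambda)>0\). For fixed \(m\) and \(\Lambda\), these manifolds fall into finitely many homeomorphism types.
\end{theorem}

The submersions \(S^{2l+1}/\Z_p\to\mathbb{CP}^l\) show that circles do occur in Theorem~\ref{thm:main}, and that Theorem~\ref{thm:even} fails in odd dimensions. The example \(S^7\to S^4\) shows that \(\sec_M\geq1\) cannot be weakened to \(\sec_M>0\) in Theorem~\ref{thm:main}. Rescaling it shows that some bound on the base is needed. Our results concern collapse through Riemannian submersions. They do not settle the question for arbitrary Gromov--Hausdorff convergence, where the fibration of \cite{Ya91} is only almost Riemannian.

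The proof replaces the missing symmetry by holonomy. Positive curvature forces the integrability tensor to reach every vertical direction along every horizontal geodesic of a definite length. Bending that geodesic therefore moves its endpoint through the fiber at a definite rate, using a bounded number of parameters. After rescaling, the parameter domain becomes all of \(\R^N\). Every compact family of loops in a rescaled limit of the fibers then factors, up to homotopy, through an open subset of \(\R^N\). A theorem of Serre makes the limit aspherical, and it follows that small fibers are homotopy tori. Finally, a second variation argument in a quotient of the limiting local cover excludes tori of dimension at least two.

\medskip
\noindent\textbf{Use of AI.}
The arguments and the text were produced by an AI system. No step depends on a computer calculation.

\medskip
\noindent\textbf{Paper organization.}
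Section~\ref{sec:prelim} collects the submersion identities and the results we quote. Section~\ref{sec:construction} constructs the holonomy maps and states three propositions, which are proved in Sections~\ref{sec:endpoint}--\ref{sec:torus}. Section~\ref{sec:completion} deduces the theorems.

\section{Preliminaries and notation}\label{sec:prelim}

\subsection{Holonomy fields and curvature conventions}
We assume \eqref{eq:H} throughout. The letters \(c,C\) denote positive constants depending only on \(m\) and \(\Lambda\). Each fiber \(F_b=\pi^{-1}(b)\) carries its intrinsic metric. Superscripts \(v,h\) denote vertical and horizontal parts. For horizontal \(X,Y\) and vertical \(U\), put
\[
 A_XY=(\nabla_XY)^v,\qquad S_XU=(\nabla_UX)^v .
\]
Then \(A\) is skew in \(X,Y\), the operator \(S_X\) is symmetric, and \((\nabla_XU)^h=-A_X^*U\); see \cite{GW09}, where \(S\) has the opposite sign. Along a horizontal curve with velocity \(X\), we write \(A=A_X\) and \(S=S_X\). A prime denotes the induced connection on the vertical or horizontal bundle. The horizontal connection along the curve agrees with the Levi--Civita connection of \(B\).

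Let \(Y+V\) be the variation field of a family of horizontal curves, split into horizontal and vertical parts. The vertical part of \(\nabla_t\partial_s=\nabla_s\partial_t\) is
\begin{equation}\label{eq:variation}
 V'=SV-2AY .
\end{equation}
Lifting a base curve defines a \emph{holonomy} diffeomorphism between the fibers over its ends. Its differential is given by the solutions of \(V'=SV\). Along a horizontal geodesic these are Jacobi fields with \(\nabla_XV=SV-A^*V\). Writing \(\mathcal R=R(\cdot,X)X\) and differentiating again gives, for vertical \(U\),
\begin{equation}\label{eq:jacobi}
 (\mathcal RU)^v=(AA^*-S'-S^2)U,\qquad
 (\mathcal RU)^h=(A^*)'U+2A^*SU .
\end{equation}
Following Speran\c ca \cite{Sp18}, we call a vertical solution of \(\nu'=-S\nu\) a \emph{dual holonomy field}. By \eqref{eq:variation},
\begin{equation}\label{eq:dual}
 \langle V,\nu\rangle'=-2\langle Y,A^*\nu\rangle .
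\end{equation}

\subsection{Bounds inherited from the base}
Set \(a=\sqrt{(\Lambda-1)/3}\) and \(r_0=1/(4\Lambda)\). Balls of radius at most \(r_0\) in \(B\) are convex. For \(b\in B\), let
\[
 \rho_b:\pi^{-1}\bigl(\overline B_{r_0}(b)\bigr)\longrightarrow F_b
\]
be holonomy along radial geodesics. Estimates of the following kind are known; compare \cite{GG16,Ta02}.

\begin{lemma}\label{lem:bounds}
\begin{enumerate}
\item[(a)] We have \(|A_XY|\leq a|X||Y|\) and \(|S_XU|\leq a|X||U|\). Holonomy along a curve of length \(\ell\) is \(e^{a\ell}\)-bi-Lipschitz.
\item[(b)] We have \(k\leq(m-1)a^2\) and \(\sec_{F_b}\geq1-2a^2\).
\item[(c)] Over \(\overline B_r(b)\), \(r\leq r_0\), we have \(|\dd\rho_b(Y)|\leq Cr|Y|\) for horizontal \(Y\). The differential of the trivialization \((\pi,\rho_b)\) and its inverse have norm at most \(1+Cr\) there.
\end{enumerate}
\end{lemma}

\begin{proof}
The bound on \(A\) is O'Neill's formula. Let \(U\) be a unit vertical field with \(U'=0\) along a unit-speed horizontal geodesic. By \eqref{eq:jacobi}, \(f=\langle SU,U\rangle\) satisfies \(f'+f^2\leq a^2\) on all of \(\R\). Hence \(|f|\leq a\), since otherwise \(f\) would blow up in finite forward or backward time. This proves (a).

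Taking the trace in \eqref{eq:jacobi} gives \((\operatorname{tr}S)'\leq(m-1)a^2-k\). Since \(\operatorname{tr}S\) is bounded, the right side is nonnegative. The Gauss equation gives the other assertion in (b).

For (c), move a point horizontally with velocity \(Y_0\), and apply \eqref{eq:variation} to the lifted radial geodesics from the moving point to \(F_b\). Here \(V\) vanishes initially, and Rauch comparison gives \(|Y|\leq C|Y_0|\). Thus \(|V|\leq Cr|Y_0|\) at the end. Vertical vectors are controlled by (a).
\end{proof}

\subsection{Results from metric geometry and topology}
Alexandrov spaces are finite-dimensional, with curvature bounded below. We use their basic theory, including strainers and quotients, from \cite{BGP92}. We also need four further results.

\begin{lemma}[Sharafutdinov retraction; see \cite{Pe07}]\label{lem:retract}
Every bounded subset of a complete nonnegatively curved Alexandrov space lies in a compact retract of that space.
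\end{lemma}

\begin{lemma}[{Petrunin \cite[Theorem~1.1]{Pe98}}]\label{lem:second}
Let \(p\ne q\) be interior points of a minimizing geodesic in an Alexandrov space of curvature at least one. Let \(L_p,L_q\) be the cones of tangent vectors orthogonal to the geodesic. Define \(\exp_p,\exp_q\) by choosing a quasigeodesic in each direction. There are a sequence \(s_l\downarrow0\) and an isometry of cones \(T:L_p\to L_q\) such that, for all \(v\in L_p\),
\[
 d\bigl(\exp_p(s_lv),\exp_q(s_lTv)\bigr)
 \leq d(p,q)\bigl(1-\tfrac12s_l^2|v|^2\bigr)+o(s_l^2).
\]
\end{lemma}

This also applies to sufficiently short geodesics when the curvature bound holds only locally, since points have small compact convex neighborhoods \cite{Pe07}.

\begin{lemma}[{Serre \cite[Chapter~IV]{Se51}}]\label{lem:serre}
Suppose that the reduced homology of a simply connected space over some field is nonzero and vanishes in large degrees. Then its loop space has nonzero homology over that field in infinitely many degrees.
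\end{lemma}

\begin{lemma}[Greene--Petersen \cite{GP92}]\label{lem:volume}
Suppose that in a closed Riemannian \(k\)-manifold every ball \(B_s(x)\) with \(s\leq s_0\) is contractible in \(B_{Ks}(x)\). Then its volume has a positive lower bound depending only on \(k,K,s_0\).
\end{lemma}

\section{Construction of the holonomy spray}\label{sec:construction}

We first describe the structure we want on a fiber and construct a candidate for it. We then state what it implies. The proofs follow in Sections~\ref{sec:endpoint}--\ref{sec:torus}.

\subsection{The lifting property}
Borrowing a term from Gromov \cite{Gr89}, we define an \emph{\((N,\lambda)\)-spray} on a closed Riemannian manifold \(F\) to be a smooth family of diffeomorphisms \(h_u:F\to F\), where \(u\in\R^N\) and \(|u|<1/\lambda\), with the following properties. We have \(h_0=\mathrm{id}\), each \(h_u\) is \(\lambda\)-bi-Lipschitz, and each map \(E_x(u)=h_u(x)\) satisfies
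\begin{equation}\label{eq:spray}
 \lambda^{-1}|\nu|\leq|(\dd E_x)_u^*\nu|\leq\lambda|\nu|
 \qquad\text{for all }u\text{ and all }\nu\in T_{E_x(u)}F .
\end{equation}
Thus \(E_x\) is a submersion. A piecewise smooth path from \(x\) of length \(\ell<\lambda^{-2}\) has a unique lift starting at \(0\) and orthogonal to \(\ker\dd E_x\). The lift has length at most \(\lambda\ell\). It depends continuously on the path and its velocity.

\subsection{Choosing the broken geodesics}\label{sec:broken}
Fix \(b\in B\), put \(L=3a+2\), and take a unit-speed geodesic \(\gamma:[0,L]\to B\) starting at \(b\). Let \(\tau=L/J\), where the integer \(J\) will be large. For
\[
 u=(u_1,\dots,u_{J-1})\in\bigoplus_{j=1}^{J-1}T_{\gamma(j\tau)}B=\R^N,
 \qquad u_0=u_J=0,
\]
let \(\gamma_u\) be the broken geodesic with vertices \(\exp_{\gamma(j\tau)}u_j\). Let \(H_u:F_b\to F_{\gamma(L)}\) be its holonomy, and set
\begin{equation}\label{eq:h}
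 h_u=H_0^{-1}\circ H_u .
\end{equation}
We will fix \(J\) first, and only then restrict the size of \(u\).

\begin{proposition}\label{prop:spray}
There are \(J\) and \(\lambda\), depending only on \(m,\Lambda\), for which \eqref{eq:h} is an \((N,\lambda)\)-spray on \(F_b\).
\end{proposition}

\subsection{Restrictions on the fibers}
The next statement concerns a single manifold. It applies to all connected fibers by Lemma~\ref{lem:bounds}(b) and Proposition~\ref{prop:spray}, after increasing \(\lambda\).

\begin{proposition}\label{prop:local}
Given \(k,N,\lambda\), there are \(\delta_0>0\) and \(K_0\geq1\) with the following property. Let \(F^k\) be closed and connected, with \(\sec_F\geq-\lambda\) and an \((N,\lambda)\)-spray. For \(x\in F\) and \(0<s\leq\delta_0\):
\begin{enumerate}
\item[(a)] every map \(S^q\to B_s(x)\), \(q\geq2\), is null-homotopic in \(B_{K_0s}(x)\);
\item[(b)] every loop in \(B_s(x)\) that is null-homotopic in \(B_{\delta_0}(x)\) is null-homotopic in \(B_{K_0s}(x)\).
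\end{enumerate}
\end{proposition}

Part (a) makes small fibers aspherical. The remaining restriction is one of parity.

\begin{proposition}\label{prop:parity}
There is \(\eps_0(m,\Lambda)>0\) with the following property. Suppose that \(B\) is simply connected and that the fibers are connected, have intrinsic diameter less than \(\eps_0\), and have fundamental group \(\Z^k\). Then \(m+j\) is odd for every \(j\) with \(1\leq j\leq k\).
\end{proposition}

\section{The derivative of the endpoint map}\label{sec:endpoint}

\begin{proof}[Proof of Proposition~\ref{prop:spray}]
Take \(\tau<r_0/4\). If \(|u|\) is small in terms of \(\tau\) and \(\Lambda\), then \(\gamma_u\) has edges of length between \(\tau/2\) and \(2\tau\), and total length \(\ell\in[L-1,L+1]\). By Toponogov's theorem applied to three consecutive vertices, we may also assume that its exterior angles sum to at most \(\tau\). Until \(J\) is fixed, the constants \(c,C\) are independent of \(\tau\).

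Lift \(\gamma_u\) from \(x\in F_b\) and parametrize by arc length. Let \(\nu\) be the continuous dual holonomy field with a prescribed unit value \(\nu(\ell)\), and put \(w=A^*\nu\). Lemma~\ref{lem:bounds} gives \(c\leq|\nu|\leq C\) and \(|w|\leq C\). Set
\[
 \eta=(\log|\nu|)'=-\frac{\langle S\nu,\nu\rangle}{|\nu|^2}.
\]
On each edge, \eqref{eq:jacobi} and the Cauchy--Schwarz inequality give
\[
 \eta'=\frac{\langle\mathcal R\nu,\nu\rangle-|w|^2+3|S\nu|^2}{|\nu|^2}-2\eta^2
 \geq\frac{\langle\mathcal R\nu,\nu\rangle-|w|^2}{|\nu|^2}.
\]
We have \(|\eta|\leq a\). Since \(S_X\) is linear in \(X\), the absolute values of the jumps of \(\eta\) sum to at most \(a\tau\). Therefore
\[
 \ell\leq\int_0^\ell\frac{\langle\mathcal R\nu,\nu\rangle}{|\nu|^2}\,\dd t
 \leq3a+\int_0^\ell\frac{|w|^2}{|\nu|^2}\,\dd t .
\]
As \(\ell\geq3a+1\), we obtain both
\begin{equation}\label{eq:two-integrals}
 \int_0^\ell|w|^2\,\dd t\geq c
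 \qquad\text{and}\qquad
 \int_0^\ell\langle\mathcal R\nu,\nu\rangle\,\dd t\leq C .
\end{equation}

The second inequality prevents \(w\) from oscillating rapidly. The operator \(\mathcal R\) is positive semidefinite, and O'Neill's formula gives \(\langle\mathcal RY,Y\rangle\leq\Lambda|Y|^2\) for horizontal \(Y\). Hence \(|(\mathcal R\nu)^h|^2\leq\Lambda\langle\mathcal R\nu,\nu\rangle\). By \eqref{eq:jacobi}, \(w'=(\mathcal R\nu)^h-3A^*S\nu\) on each edge. Integrating over the edges gives
\begin{equation}\label{eq:w-prime}
 \int_0^\ell|w'|^2\,\dd t\leq C .
\end{equation}
In a parallel frame, \(w\) thus varies by at most \(C\sqrt\tau\) on an edge. It jumps by at most \(C\tau\) at a vertex.

Now move each interior vertex of \(\gamma_u\) with velocity equal to the projection of the right-hand value of \(w\) there. This corresponds to a parameter vector \(\dot u\) with \(|\dot u|\leq C\sqrt J\). On each edge the variation field \(Y\) is a Jacobi field of \(B\). In a parallel frame it differs from the linear interpolation of its end values by at most \(C\tau^2\). Consequently \(|Y-w|\leq C\sqrt\tau\) except on the first and last edges, where \(|Y|\leq C\). By \eqref{eq:dual} and \eqref{eq:two-integrals},
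\[
 \bigl|\langle\partial_{\dot u}H_u(x),\nu(\ell)\rangle\bigr|
 =2\left|\int_0^\ell\langle Y,w\rangle\,\dd t\right|
 \geq2c-C\sqrt\tau .
\]
Fix \(J\) so that the right side is at least \(c\). This is the lower bound in \eqref{eq:spray} for the map \(u\mapsto H_u(x)\). The upper bound follows from \eqref{eq:dual} as well, because every parameter variation has \(|Y|\leq C|\dot u|\). Finally, all \(H_u\) are uniformly bi-Lipschitz by Lemma~\ref{lem:bounds}(a). Composing with \(H_0^{-1}\) proves the proposition.
\end{proof}

\section{Topology of the rescaled limits}\label{sec:limits}

Let \(F_i\) satisfy the hypotheses of Proposition~\ref{prop:local}, let \(x_i\in F_i\), and let \(\delta_i\to0\). Put \(Z_i=\delta_i^{-1}F_i\). After passing to a subsequence, \((Z_i,x_i)\) converges to a complete nonnegatively curved Alexandrov space \((Y,y_*)\). We measure distances between points of \(Z_i\) and \(Y\) in a metric space realizing the convergence. Until Section~\ref{sec:shrink}, assume that \(d=\dim Y\geq1\).

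Rescale the spray parameter by \(\delta_i^{-1}\) too. The constant in \eqref{eq:spray} is unchanged, while the radius of the parameter ball tends to infinity. Thus paths of any fixed length in \(Z_i\) lift once \(i\) is large.

\subsection{Charts at every point}

\begin{lemma}\label{lem:charts}
After passing to a subsequence, \(Y\) is covered by balls with the following property. The ball has a bi-Lipschitz homeomorphism \(f\) onto an open subset of \(\R^d\). This map is a uniform limit of smooth maps \(f_i\) on the corresponding subsets of \(Z_i\), with \(|\dd f_i^*v|\geq\kappa|v|\) for some \(\kappa>0\) independent of \(i\).
\end{lemma}

\begin{proof}
Choose a \((d,\theta)\)-strained point \(y_0\in Y\), with \(\theta\) small. Its distance coordinates form a bi-Lipschitz chart \(f\) near \(y_0\) \cite[Section~5]{BGP92}. Approximate the strainer in \(Z_i\). For large \(i\), the resulting points form a \((d,2\theta)\)-strainer on a ball of fixed radius. At each point of that ball, the directions to any one strainer point are close to each other, and the \(d\) directions are almost orthonormal. Smoothing the distance functions by convolution at a sufficiently small scale gives \(f_i\), with almost orthonormal gradients.

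Let \(y\in Y\) be arbitrary, and choose \(y_i\to y\) and \(y_{0,i}\to y_0\). Lifting a minimizing geodesic gives \(u_i\) with \(h_{u_i}(y_i)=y_{0,i}\). A subsequence of the maps \(h_{u_i}\) converges to a bi-Lipschitz homeomorphism \(h\) of \(Y\) with \(h(y)=y_0\). Then \(f\circ h\) and \(f_i\circ h_{u_i}\) have the required properties near \(y\), on a ball whose radius is independent of \(y\). Apply a diagonal argument to a countable dense set of points \(y\).
\end{proof}

In particular \(Y\) is a topological manifold, hence a Euclidean neighborhood retract. A partition of unity followed by the retraction gives, for each fixed \(R\) and large \(i\), continuous maps
\[
 \psi_i:B_R(x_i)\longrightarrow Y,\qquad \sup_x d(x,\psi_i(x))\longrightarrow0 .
\]

\subsection{Following a homotopy in the approximating manifolds}

\begin{lemma}\label{lem:follow}
Let \(Q\subset Y\) be compact and let \(\theta>0\). There is \(\beta>0\) such that the following holds for all large \(i\). Let \(P\) be a compact space, and let \(\alpha:P\times[0,1]\to Q\) and \(\sigma_0:P\to Z_i\) be continuous, with \(d(\sigma_0(z),\alpha(z,0))\leq\beta\). Then \(\sigma_0\) extends to a homotopy \(\sigma:P\times[0,1]\to Z_i\) with \(d(\sigma,\alpha)<\theta\).

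The paths \(\sigma(z,\cdot)\) are piecewise smooth with a common subdivision, and their velocities depend continuously on \(z\). Their lengths have a bound depending on \(Q,\theta,\alpha\), but not on \(i\). The threshold for \(i\) depends only on \(Q\) and \(\theta\).
\end{lemma}

\begin{proof}
Choose finitely many charts \(f^{1},\dots,f^{l}\) from Lemma~\ref{lem:charts}, and continuous functions \(\chi_j:Y\to[0,1]\) compactly supported in their domains, such that the sets \(\{\chi_j=1\}\) cover \(Q\).

Given nearby points \(x\in Z_i\) and \(y\in Q\), move \(x\) in \(l\) stages. At stage \(j\), starting from the current point \(x'\), lift the straight segment with displacement
\[
 \chi_j(y)\bigl(f^j(y)-f_i^j(x')\bigr)
\]
orthogonally to \(\ker\dd f_i^j\). If \(\chi_j(y)=0\), do not move. The length of this stage is at most a fixed multiple of \(d(x',y)+o(1)\), where the error is uniform as \(i\to\infty\). At a stage with \(\chi_j(y)=1\), the new point \(x''\) has \(f_i^j(x'')=f^j(y)\), so \(d(x'',y)=o(1)\). Later stages keep this distance \(o(1)\).

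Thus there are \(\beta_0>0\), \(K\geq1\), and \(e_i\to0\) such that, for large \(i\) and \(d(x,y)\leq\beta_0\), all stages stay in their charts. The resulting path has length at most \(K(d(x,y)+e_i)\), ends within \(e_i\) of \(y\), and depends continuously on \((x,y)\), together with its velocity.

Choose \(\beta\leq\beta_0/2\) with \((3K+2)\beta<\theta\), and take \(i\) so large that \(e_i\leq\beta\). Subdivide \([0,1]\) so that every \(\alpha(z,\cdot)\) has oscillation at most \(\beta\) on each subinterval. On each subinterval apply the construction, with target the value of \(\alpha(z,\cdot)\) at its right end. The error at each subdivision point is at most \(\beta\), so errors do not accumulate. Each piece has length at most \(3K\beta\) and stays within \((3K+2)\beta\) of \(\alpha\).
\end{proof}

\subsection{The loop space of the limit}

\begin{lemma}\label{lem:aspherical}
The space \(Y\) is aspherical.
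\end{lemma}

\begin{proof}
Let \(O\) be a contractible open neighborhood of \(y_*\), and let \(\Omega_O\) be the space of paths in \(Y\) with both ends in \(O\). It fibers over \(O\times O\), so the inclusion of the based loop space \(\Omega Y\) in \(\Omega_O\) is a weak homotopy equivalence.

Let \(\alpha:P\to\Omega Y\) be a map from a finite complex. Apply Lemma~\ref{lem:follow} with \(\sigma_0\equiv x_i\) and \(\theta\) small. We obtain paths \(\sigma_z\) starting at \(x_i\), of length at most some \(\ell\) independent of \(i\). Take \(\psi_i\) on a ball of radius \(R>\lambda(\lambda\ell+1)\). For large \(i\), the family \(\psi_i\circ\sigma_z\) is uniformly close to \(\alpha\). Since \(Y\) is a neighborhood retract, it is homotopic to \(\alpha\) as a map \(P\to\Omega_O\), provided \(\theta\) was small enough.

Fix such an \(i\), large enough that the rescaled parameter ball has radius greater than \(\lambda\ell+1\). Write \(E=E_{x_i}\), and lift \(\sigma_z\) through \(E\) to \(\widetilde\sigma_z\). Define
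\[
 U=\{u\in\R^N:|u|<\lambda\ell+1,\ \psi_i(E(u))\in O\},
 \qquad \Theta(u)(t)=\psi_i(E(tu)).
\]
The set \(U\) is open, and \(\Theta\) maps it continuously to \(\Omega_O\). Deform \(\widetilde\sigma_z\) linearly, with fixed ends, to the straight segment from \(0\) to \(\widetilde\sigma_z(1)\). This shows that \(\alpha\) is homotopic to the composite
\[
 P\longrightarrow U\xrightarrow{\ \Theta\ }\Omega_O,
 \qquad z\longmapsto\Theta(\widetilde\sigma_z(1)).
\]
An open subset of \(\R^N\) has no homology in degrees greater than \(N\). Every homology class of \(\Omega Y\) comes from a finite complex, so \(H_q(\Omega Y)=0\) for \(q>N\), with any coefficients.

The loop space of the universal cover \(\widetilde Y\) is a component of \(\Omega Y\), and \(\widetilde Y\) is a finite-dimensional manifold. By Lemma~\ref{lem:serre}, it is acyclic over every field. It is therefore acyclic over \(\Z\), and contractible by the Hurewicz and Whitehead theorems.
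\end{proof}

\subsection{Shrinking spheres and disks}\label{sec:shrink}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
We claim that there are \(\delta_0,K_0\) such that, for \(\delta\leq\delta_0\):
\begin{enumerate}
\item[(i)] every map \(S^q\to B_\delta(x)\), \(q\geq2\), is homotopic in \(B_{K_0\delta}(x)\) to a map into \(B_{\delta/2}(x)\);
\item[(ii)] every loop in \(B_{\delta/K_0}(x)\) that is null-homotopic in \(B_\delta(x)\) is null-homotopic in \(B_{\delta/2}(x)\).
\end{enumerate}
Iterating (i) until the radius is below the injectivity radius gives (a). Iterating (ii) from \(\delta=\delta_0\), as long as \(\delta\geq K_0s\), gives (b).

If the claim fails, there are counterexamples \((F_i,x_i)\) with \(\delta_i\leq1/i\) and \(K_0=i\). Form the limit \(Y\) as above. It is not a point, since otherwise \(Z_i=B_{1/2}(x_i)\) for large \(i\) and both assertions hold. Lemma~\ref{lem:retract} gives a compact retract \(Q\supset B_2(y_*)\). We apply Lemma~\ref{lem:follow} to this \(Q\), with \(\theta=1/8\).

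Let \(g:S^q\to B_1(x_i)\), \(q\geq2\). By Lemma~\ref{lem:aspherical}, \(\psi_i\circ g\) is homotopic to the constant map \(y_*\). Retract the homotopy into \(Q\), and follow it starting from \(g\). The resulting homotopy stays in a ball of fixed radius and ends in \(B_{1/2}(x_i)\). The threshold for \(i\) is independent of \(g\) and \(q\), so (i) holds for large \(i\).

Next let \(g:D^2\to B_1(x_i)\) have boundary in \(B_{1/i}(x_i)\). Choose a contractible open neighborhood \(O\subset B_{1/8}(y_*)\) of \(y_*\). For large \(i\), the boundary of \(\psi_i\circ g\) lies in \(O\). Since \(\pi_2(Y,O)=0\), this disk is homotopic, relative to its boundary, to a disk in \(O\). Retract the homotopy into \(Q\) and follow it starting from \(g\). The boundary stays in \(B_{1/2}(x_i)\) throughout, and the final disk lies there too. Thus (ii) also holds for large \(i\), a contradiction.
\end{proof}

\section{The second variation along a small torus}\label{sec:torus}

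We prove Proposition~\ref{prop:parity} by adapting the argument of Berger and Sugahara \cite{Be66,Su82} to a limit of local covers. Suppose that it fails. By Lemma~\ref{lem:bounds}(b), there are fixed \(k\) and \(j\), with \(1\leq j\leq k\) and \(m+j\) even, and submersions \(\pi_i:M_i\to B_i\) as in the proposition whose fibers have intrinsic diameter at most \(e_i\to0\). All limits below are taken along one nonprincipal ultrafilter. Write \(B_\infty\) for the compact limit of the bases.

\subsection{The limit of the deck groups}
The bases are simply connected and the fibers have abelian fundamental group. Hence the groups \(\pi_1(F_b)\), \(b\in B_i\), are canonically identified with one group \(\Gamma_i\cong\Z^k\). For \(\gamma\in\Gamma_i\), let \(|\gamma|_b\) be the least length of a closed curve in \(F_b\) representing \(\gamma\). For every \(x\) in the universal cover \(\widetilde F_b\),
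\begin{equation}\label{eq:displacement}
 |\gamma|_b\leq d(x,\gamma x)\leq|\gamma|_b+2e_i,
 \qquad |\gamma|_{b'}\leq e^{a\,d(b,b')}|\gamma|_b .
\end{equation}
Let \(G\) be the group of sequences \((\gamma_i)\) of bounded length, modulo those whose length has limit zero. By \eqref{eq:displacement}, \(G\) does not depend on the choice of base points. Each \(b=\lim b_i\) gives it an invariant metric \(|\cdot|_b\), for which the orbit map is an isometry onto the pointed limit of \(\widetilde F_{b_i}\).

\begin{lemma}\label{lem:group}
The group \(G\) is isomorphic to \(\R^k\), and the \(|\cdot|_b\) are Euclidean norms depending continuously on \(b\in B_\infty\).
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:bounds}(b), \((G,|\cdot|_b)\) is an Alexandrov space of dimension at most \(k\). The translations form a closed subgroup of its isometry group, which is a Lie group \cite{FY94}. So \(G\) is a connected abelian Lie group of dimension at most \(k\).

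Choose \(x_i\in\widetilde F_{b_i}\). The finite set \(\Sigma_i=\{\gamma:d(x_i,\gamma x_i)\leq1\}\) generates \(\Gamma_i\) for large \(i\). Choose \(k\) of its elements whose determinant has maximal absolute value, and let \(\Phi_i:\Gamma_i\to\R^k\) be the homomorphism sending them to the standard basis. Cramer's rule gives \(\Phi_i(\Sigma_i)\subset[-1,1]^k\). Hence \(d(x_i,\gamma x_i)\leq1/l\) implies \(\|\Phi_i(\gamma)\|_\infty\leq1/l\) for each positive integer \(l\). Also, subdividing a geodesic writes an element of bounded length as a sum of boundedly many elements of \(\Sigma_i\). The \(\Phi_i\) therefore induce a continuous homomorphism \(G\to\R^k\). Its image is a linear subspace containing the standard basis. Thus \(G\cong\R^k\).

Divide a minimizing geodesic in \(G\) into at least three pieces of equal length. Interchanging the increments of two adjacent pieces gives a minimizing geodesic with the same ends, sharing a segment with the first. Geodesics do not branch, so the increments are equal. Thus geodesics are straight and \(|\cdot|_b\) is a norm. A normed space with a lower curvature bound is Euclidean. Continuity in \(b\) follows from \eqref{eq:displacement}.
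\end{proof}

\subsection{Selecting an orbit of least displacement}
Choose a subspace \(W\subset G\) of codimension \(j\), and a nonzero linear functional \(\zeta\) on \(G\) vanishing on \(W\). Let \(b=\lim b_i\) maximize the dual norm of \(\zeta\), and normalize this maximum to one. Then there is \(\xi\in G\) with
\begin{equation}\label{eq:zeta}
 \zeta(\xi)=|\xi|_b=1,\qquad
 \zeta(g)\leq|g|_{b'}\quad\text{for all }g\in G,\ b'\in B_\infty .
\end{equation}

Let \(\widehat M_i\) be the universal cover of \(\pi_i^{-1}(\overline B_{r_0}(b_i))\), and let \(\widehat X\) be their pointed limit, with base points over \(b_i\). Lemma~\ref{lem:bounds}(c) identifies \(\widehat X\) with \(\overline B_{r_0}(b)\times G\) by a bi-Lipschitz map. The group \(G\) acts isometrically, by translation in the second factor. Near the fiber over \(b\), both \(\widehat X\) and
\[
 X=\widehat X/W
\]
have curvature at least one locally, by the local Toponogov theorem and passage to limits and quotients. Let \(p\in X\) be the image of \((b,0)\). The bi-Lipschitz constant in Lemma~\ref{lem:bounds}(c) tends to one as \(r\to0\), and the bases have bounded geometry. Hence the tangent cone at \(p\) is the Euclidean space \(\R^m\times(G/W,|\cdot|_b)\), of dimension \(m+j\).

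Let \(\phi_t\) be the isometry of \(X\) induced by \(t\xi\).

\begin{lemma}\label{lem:calibration}
There is \(t_0>0\) such that \(d(x,\phi_tx)\geq t\) for all \(x\) near \(p\) and all \(0\leq t\leq t_0\). Equality holds at \(x=p\).
\end{lemma}

\begin{proof}
We have \(d(p,\phi_tp)\leq|t\xi|_b=t\). Since \(\zeta\) equals \(t\) on \(t\xi+W\), it suffices to prove
\begin{equation}\label{eq:calibration}
 \zeta(g)\leq d(x,gx)
\end{equation}
whenever \(x\in\widehat X\) lies over a point \(b'\) near \(b\) and \(\ell=d(x,gx)\) is small.

The radial maps \(\rho\) lift to the covers, commute with the deck groups, and pass to the limit. Identify the fiber over \(b'\) with \(G\) by the orbit map of \(x\), and put \(z=\zeta\circ\rho_{b'}\). Then \(z(g'y)=z(y)+\zeta(g')\) for \(g'\in G\).

Consider points \(y_1,y_2\) over \(\overline B_r(b')\), at small distance \(s\), whose projections have distance \(s_B\). Transport \(y_2\) radially to the fiber of \(y_1\). The result is \(g'y_1\) for some \(g'\in G\). Let \(v\) be the norm of \(g'\) in that fiber. Lemma~\ref{lem:bounds}(c), centered at the projection of \(y_1\), gives
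\[
 v^2+s_B^2\leq(1+Cs)^2s^2 .
\]
The points \(g'y_1\) and \(y_2\) are joined by a limit of horizontal geodesics, of length \(s_B\), lying over \(\overline B_r(b')\). By the same lemma, their images under \(\rho_{b'}\) are within \(Crs_B\) in the fiber. Thus \eqref{eq:zeta} gives
\[
 z(y_2)-z(y_1)\leq v+Crs_B .
\]

Divide a minimizing geodesic from \(x\) to \(gx\) into \(l\) equal pieces. Let \(\mu\) and \(V\) be the sums of the corresponding numbers \(s_B\) and \(v\). All subdivision points lie over \(\overline B_\mu(b')\). Put \(\ell'=(1+C\ell/l)\ell\). The triangle inequality in \(\R^2\) gives \(V^2+\mu^2\leq\ell'^2\). Therefore
\[
 \zeta(g)\leq V+C\mu^2\leq\ell'-\frac{\mu^2}{2\ell'}+C\mu^2\leq\ell',
\]
provided \(\ell'\leq1/(2C)\). Letting \(l\to\infty\) proves \eqref{eq:calibration}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:parity}]
We conclude as in Petrunin's proof of Synge's theorem \cite{Pe98}. By Lemma~\ref{lem:calibration}, short arcs of the orbit \(\phi_tp\) are minimizing geodesics. Fix a small \(t>0\) and put \(q=\phi_tp\). Choose \(\exp_p\), and define \(\exp_q\) by transporting this choice with \(\phi_t\). Let \(T\) and \(s_l\) be given by Lemma~\ref{lem:second}, and put \(P=(\dd\phi_t)^{-1}T\). For unit \(v\in L_p\),
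\[
 d\bigl(\exp_p(s_lv),\phi_t\exp_p(s_lPv)\bigr)
 \leq t\bigl(1-\tfrac12s_l^2\bigr)+o(s_l^2).
\]
The map \(P\) is an orthogonal transformation of a Euclidean space of odd dimension \(m+j-1\). It has a unit eigenvector \(v\), and \(P^2v=v\). Apply the inequality to \(v\) and to \(Pv\). For \(x_l=\exp_p(s_lv)\) and large \(l\), we obtain
\[
 d(x_l,\phi_{2t}x_l)\leq2t\bigl(1-\tfrac12s_l^2\bigr)+o(s_l^2)<2t .
\]
This contradicts Lemma~\ref{lem:calibration}.
\end{proof}

\section{Completion of the proofs}\label{sec:completion}

By Lemma~\ref{lem:bounds}(b) and Proposition~\ref{prop:spray}, we may take the constants \(\delta_0,K_0\) of Proposition~\ref{prop:local} to depend only on \(m,\Lambda\).

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that \(F_b\) has diameter less than \(\eps<r_0\) in \(M\). Applying \(\rho_b\) to minimizing geodesics between its points shows that it is connected, with intrinsic diameter at most \(C\eps\). Since \(B\) has diameter at most \(\pi\), Lemma~\ref{lem:bounds}(a) gives the same conclusion for every fiber \(F\). Pull the submersion back to the universal cover of \(B\). This preserves \eqref{eq:H} and the fibers, so we may assume that \(B\) is simply connected.

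Choose \(\eps\) so that \(C\eps<\min\{\delta_0,\eps_0\}\). By Proposition~\ref{prop:local}(a), \(F\) is aspherical, so \(\pi_1(F)\) is torsion-free. In the exact sequence
\[
 \pi_2(B)\longrightarrow\pi_1(F)\longrightarrow\pi_1(M),
\]
the first map has central image, and the last group is finite by Myers's theorem. Thus the center of \(\pi_1(F)\) has finite index. By Schur's theorem its commutator subgroup is finite, hence trivial. Since \(F\) is a closed aspherical \(k\)-manifold, it follows that \(\pi_1(F)\cong\Z^k\).

Proposition~\ref{prop:parity} now shows that \(m+1,\dots,m+k\) are all odd. Hence \(k=1\) and \(m\) is even.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:even}]
By Synge's theorem, the universal cover of \(M\) has degree at most two. Passing to the universal covers of \(M\) and \(B\), we may assume that both are simply connected. The fibers are then connected.

We first transfer Proposition~\ref{prop:local}(b) to \(M\). For \(x\in F_b\) and small \(s\), radial transport deforms \(B^M_s(x)\), inside \(B^M_{2s}(x)\), into \(B^{F_b}_{Cs}(x)\). Choose \(r_1=r_1(m,\Lambda)>0\) so that \(\rho_b\) maps \(B^M_{r_1}(x)\) into \(B^{F_b}_{\delta_0}(x)\). It follows that a loop in \(B^M_s(x)\) which is null-homotopic in \(B^M_{r_1}(x)\) is null-homotopic in \(B^M_{Cs}(x)\).

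Fix \(\ell_0=\ell_0(m,\Lambda)>0\) with \(C\ell_0<r_1/4\). Call a loop \(\sigma\) in \(M\) of length at most \(\ell_0\) \emph{trivial} if it is null-homotopic in \(B^M_{r_1}(\sigma(0))\). A trivial loop is then null-homotopic in \(B^M_{r_1/4}(\sigma(0))\). Consequently, two sufficiently close loops of length at most \(\ell_0\) are either both trivial or both nontrivial.

If a nontrivial loop existed, the Arzel\`a--Ascoli theorem would give a shortest one. It would be a nonconstant closed geodesic with no shorter loop nearby. Synge's second variation argument excludes such a geodesic in an oriented, even-dimensional, positively curved manifold. Hence every loop of length at most \(\ell_0\) is trivial.

Let \(s\leq\min\{\delta_0,\ell_0/3\}\). The fundamental group of \(B^{F_b}_s(x)\) is generated by loops at \(x\) of length at most \(3s\). These are trivial, and applying \(\rho_b\) shows that they are null-homotopic in \(B^{F_b}_{\delta_0}(x)\). By both parts of Proposition~\ref{prop:local}, the inclusion
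\[
 B^{F_b}_s(x)\longrightarrow B^{F_b}_{K_0s}(x)
\]
is zero on all homotopy groups. Contracting one skeleton at a time shows that \(B^{F_b}_s(x)\) is contractible in \(B^{F_b}_{K_0^ks}(x)\) for all \(s\leq c\). Lemma~\ref{lem:volume} gives \(\vol F_b\geq c\) for every \(b\). The bounds on the base give \(\vol B\geq c\), so
\[
 \vol M=\int_B\vol F_b\,\dd b\geq v(m,\Lambda).
\]

Finally, \(M\) has diameter at most \(\pi\), and its dimension is bounded by Lemma~\ref{lem:bounds}(b). Grove, Petersen, and Wu \cite{GPW90} proved that closed manifolds of a fixed dimension at least four, with a lower curvature bound, an upper diameter bound, and a positive lower volume bound, have finitely many homeomorphism types. This completes the proof.
\end{proof}

\begin{thebibliography}{GPW90}
\small
\bibitem[AK15]{AK15} M.~Amann and L.~Kennard, Positive curvature and rational ellipticity, \emph{Algebr. Geom. Topol.} 15 (2015).
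\bibitem[Ber66]{Be66} M.~Berger, Trois remarques sur les vari\'et\'es riemanniennes \`a courbure positive, \emph{C. R. Acad. Sci. Paris} 263 (1966).
\bibitem[BGP92]{BGP92} Yu.~Burago, M.~Gromov, and G.~Perelman, A.~D.~Alexandrov spaces with curvature bounded below, \emph{Russian Math. Surveys} 47 (1992).
\bibitem[Fuk90]{Fu90} K.~Fukaya, Hausdorff convergence of Riemannian manifolds and its applications, \emph{Adv. Stud. Pure Math.} 18-I (1990).
\bibitem[FY94]{FY94} K.~Fukaya and T.~Yamaguchi, Isometry groups of singular spaces, \emph{Math. Z.} 216 (1994).
\bibitem[GG16]{GG16} D.~Gonz\'alez-\'Alvaro and L.~Guijarro, Soft restrictions on positively curved Riemannian submersions, \emph{J. Geom. Anal.} 26 (2016).
\bibitem[GR18]{GR18} D.~Gonz\'alez-\'Alvaro and M.~Radeschi, A note on the Petersen--Wilhelm conjecture, \emph{Proc. Amer. Math. Soc.} 146 (2018).
\bibitem[GP92]{GP92} R.~Greene and P.~Petersen, Little topology, big volume, \emph{Duke Math. J.} 67 (1992).
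\bibitem[GW09]{GW09} D.~Gromoll and G.~Walschap, \emph{Metric Foliations and Curvature}, Birkh\"auser, 2009.
\bibitem[Gro89]{Gr89} M.~Gromov, Oka's principle for holomorphic sections of elliptic bundles, \emph{J. Amer. Math. Soc.} 2 (1989).
\bibitem[GPW90]{GPW90} K.~Grove, P.~Petersen, and J.-Y.~Wu, Geometric finiteness theorems via controlled topology, \emph{Invent. Math.} 99 (1990); erratum, 104 (1991).
\bibitem[LP26]{LP26} X.~Li and P.~Petersen, Positive sectional curvature on \(S^7\times S^7\) and Riemannian submersions onto a factor, arXiv:2612.08416.
\bibitem[LX26]{LX26} K.~Liu and H.~Xu, Positive sectional curvature on \(S^2\times S^3\times S^2\), arXiv:2612.19579.
\bibitem[O'N66]{ON66} B.~O'Neill, The fundamental equations of a submersion, \emph{Michigan Math. J.} 13 (1966).
\bibitem[Pet98]{Pe98} A.~Petrunin, Parallel transportation for Alexandrov space with curvature bounded below, \emph{Geom. Funct. Anal.} 8 (1998).
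\bibitem[Pet07]{Pe07} A.~Petrunin, Semiconcave functions in Alexandrov's geometry, \emph{Surv. Differ. Geom.} 11 (2007).
\bibitem[PRT99]{PRT99} A.~Petrunin, X.~Rong, and W.~Tuschmann, Collapsing vs.\ positive pinching, \emph{Geom. Funct. Anal.} 9 (1999).
\bibitem[Ron96]{Ro96} X.~Rong, The almost cyclicity of the fundamental groups of positively curved manifolds, \emph{Invent. Math.} 126 (1996).
\bibitem[Ser51]{Se51} J.-P.~Serre, Homologie singuli\`ere des espaces fibr\'es. Applications, \emph{Ann. of Math.} 54 (1951).
\bibitem[Spe18]{Sp18} L.~Speran\c ca, On Riemannian foliations over positively curved manifolds, \emph{J. Geom. Anal.} 28 (2018).
\bibitem[Sug82]{Su82} K.~Sugahara, The isometry group and the diameter of a Riemannian manifold with positive curvature, \emph{Math. Japon.} 27 (1982).
\bibitem[Tap02]{Ta02} K.~Tapp, Finiteness theorems for submersions and souls, \emph{Proc. Amer. Math. Soc.} 130 (2002).
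\bibitem[Wil92]{Wi92} F.~Wilhelm, Collapsing to almost Riemannian spaces, \emph{Indiana Univ. Math. J.} 41 (1992).
\bibitem[Yam91]{Ya91} T.~Yamaguchi, Collapsing and pinching under a lower curvature bound, \emph{Ann. of Math.} 133 (1991).
\end{thebibliography}

\end{document}
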